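\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumitem}
\setlist{nolistsep}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Opp}{\mathsf{Opp}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the failure of the Moufang condition for twin buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20E42, 51E24, 20G44}
\keywords{Twin Buildings, Moufang Condition, Root Elations, Kac--Moody Groups}

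\begin{abstract}
We show that thick irreducible $2$-spherical twin buildings of rank at least three need not be Moufang. In every rank $n\geq3$ we construct $2^{\aleph_0}$ pairwise non-isomorphic examples with trivial automorphism group. Each of the four polygons $B_2(2)$, $G_2(2)$, $G_2(3)$, ${}^2F_4(2)$ excluded in the theorem of M\"uhlherr and Ronan gives rise to such examples on its own, so their list is sharp. The examples arise from twin buildings of Kac--Moody groups by applying a root elation to only a part of its support. The construction also shows that the split Kac--Moody groups involved are not finitely presented.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic discoveries of Jacques Tits is that, for spherical buildings, symmetry is a consequence of the axioms: a thick irreducible spherical building of rank at least three is Moufang \cite{T74,T77}. He deduced this from his extension theorem for local isometries. For polar spaces, Busch \cite{Bu} recently obtained the root elations without the extension theorem, by writing them down in a residue and copying them to opposite residues. This raises the question of whether opposition alone forces the Moufang property.

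The natural setting for this question is that of twin buildings, which Ronan and Tits introduced in order to axiomatize opposition. Twin trees need not have any nontrivial automorphism \cite{RT}. But Tits conjectured that the extension theorem holds for $2$-spherical twin buildings \cite{T92}, which would make all thick irreducible ones of rank at least three Moufang. M\"uhlherr and Ronan \cite{MR} proved this provided that no rank two residue is one of the four polygons
\begin{equation}\label{four}
B_2(2),\qquad G_2(2),\qquad G_2(3),\qquad {}^2F_4(2);
\end{equation}
see also \cite[Theorem~8.27]{AB}. Several results hold without this restriction. The irreducible rank two residues are always Moufang \cite{T92,Ro}. Each half is determined by the local structure \cite{BCM}. The extension theorem holds in the $3$-spherical and in the affine case \cite{BM}. On the other hand, Bischof \cite{Bi} disproved the extension conjecture by constructing uncountably many twin buildings of type $(4,4,4)$ over $\F_2$. His examples come from groups and are all Moufang. As far as we know, it has remained open whether the Moufang property can fail.

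In this article we show that it can fail completely. \emph{For every $n\geq3$ and every polygon $\Gamma$ in \eqref{four}, there are $2^{\aleph_0}$ pairwise non-isomorphic thick irreducible $2$-spherical twin buildings of rank $n$ with trivial automorphism group, all of whose rank two residues are copies of $\Gamma$ or projective planes} (Corollary~\ref{main}). So none of the four exceptions can be removed, either for the Moufang property or for the extension theorem.

The examples are obtained by changing the twinning of a Moufang twin building while keeping its two halves. This works for every irreducible $2$-spherical Kac--Moody group over $\F_2$ whose Coxeter diagram contains a triangle with two labels at least $4$. It works over $\F_3$ if one of these labels is $6$ (Theorem~\ref{rigid}). We also deduce that none of these groups is finitely presented (Theorem~\ref{fp}). This was known for type $(4,4,4)$ over $\F_2$ \cite{Bi}, whereas $2$-spherical Kac--Moody groups over larger finite fields are finitely presented \cite{AM}. We do not settle every diagram; for instance, the types $(3,3,4)$ and $(2,4,6)$ are not covered.

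The key point is that, in these buildings, the set of chambers moved by a suitable root elation $z$ is disconnected in both halves. We choose a component $A_\pm$ in each half and replace the codistance $\delta(x,y)$ by $\delta(zx,y)$ on $A_+\times A_-$. This resembles Moulton's non-Desarguesian plane \cite{Mo}, in which a product is changed only when both factors are negative. As in \cite{Bi}, the small fields enter through the fact that two simple root groups need not generate the unipotent group of a rank two residue. Our proofs do not use the results of \cite{Bi}.

\section{Preliminaries}

Our general reference is \cite{AB}. Throughout, $(W,S)$ is an irreducible Coxeter system of finite rank. It is \emph{$2$-spherical}, that is, the order $m_{ij}$ of $ij$ is finite for all $i,j\in S$.

\subsection{Roots}

Put $c_{ij}=\cos(\pi/m_{ij})$. Let $V$ be the real vector space with basis $(\alpha_i)_{i\in S}$ and bilinear form $(\alpha_i,\alpha_j)=-c_{ij}$, and let $\Phi\subseteq V$ be the root system. For $I\subseteq S$ we use the usual notation $W_I$, $V_I$, $\Phi_I$. The reflection in a root $\alpha$ is $r_\alpha$. We also view $\alpha$ as the half-space $\{w\in W\mid w^{-1}\alpha>0\}$, so that the positive roots are those containing $1$.

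\begin{fact}\label{roots}
\begin{enumerate}[label=(\roman*)]
\item If $\alpha,\beta$ are positive roots and some $w\in W$ lies in neither, then $(\alpha,\beta)>-1$.
\item For every $w\in W$ there is an element of $W_I$ that lies in the same roots of $\Phi_I$ as $w$.
\item The nonzero coefficients of a positive root are at least $1$.
\end{enumerate}
\end{fact}

If (i) failed, infinitely many roots would be positive combinations of $\alpha$ and $\beta$, and $w^{-1}$ would make all of them negative. For (ii), write $w=w_Iw'$ with $w_I\in W_I$ and $w'$ shortest in $W_Iw$, and take $w_I$. For (iii), see \cite{Br}.

\subsection{Twin buildings}

Buildings are thick, of type $(W,S)$, and viewed as sets of chambers. Their automorphisms preserve types. Connectedness refers to galleries. For a set $Y$ of chambers, $E(Y)$ is the union of the panels meeting $Y$. The \emph{support} $\supp g$ of an automorphism $g$ is the set of chambers it moves.

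\begin{defn}\label{twinning}
A \emph{twinning} of two buildings $\Delta_+,\Delta_-$ is a map $\delta\colon\Delta_+\times\Delta_-\to W$ with the following properties.
\begin{enumerate}
\item[(Tw$+$)] For every $y\in\Delta_-$ and every $i$-panel $P$ of $\Delta_+$, the map $\delta(\cdot,y)$ takes exactly two values $w,iw$ on $P$, and it takes the longer one exactly once.
\item[(Tw$-$)] The same holds for $\delta(x,\cdot)$ on the $i$-panels of $\Delta_-$, with values $w,wi$.
\end{enumerate}
The triple $(\Delta_+,\Delta_-,\delta)$ is a \emph{twin building}, and $x,y$ are \emph{opposite} if $\delta(x,y)=1$. An \emph{isomorphism} $\delta\to\delta'$ between two twinnings is an element $\varphi=(\varphi_+,\varphi_-)$ of $\Aut\Delta_+\times\Aut\Delta_-$ with $\delta'(\varphi x,\varphi y)=\delta(x,y)$ for all $x,y$.
\end{defn}

This is a reformulation of the usual axioms. The following facts, and their versions with the halves interchanged, follow directly from it.

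\begin{fact}\label{twin}
\begin{enumerate}[label=(\roman*)]
\item If $x,y$ are opposite, then non-opposition is a bijection between their $i$-panels.
\item If $Y\subseteq\Delta_-$ is an apartment or the support of a nontrivial automorphism, then every $x\in\Delta_+$ is opposite some chamber of $Y$.
\item If $\delta(x,y)$ is the Weyl distance from $x$ to $x'$, then $x'$ is opposite $y$. Hence $x=x'$ as soon as $\delta(x,\cdot)$ and $\delta(x',\cdot)$ agree on a set that $\delta(x,\cdot)$ maps onto $W$, for instance on $\Delta_-$.
\end{enumerate}
\end{fact}

For (ii), note that no panel meets $Y$ in exactly one chamber, and minimize the length of $\delta(x,\cdot)$ on $Y$.

\begin{defn}
A twin building is \emph{Moufang} if, for every twin root, the automorphisms fixing pointwise all panels that have two chambers in the twin root act transitively on the twin apartments containing it. These automorphisms are the \emph{root elations}.
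\end{defn}

The automorphism group of a Moufang twin building is transitive on pairs of opposite chambers. In particular, it is not trivial.

\subsection{Root groups}

Let $(G,(U_\alpha)_{\alpha\in\Phi})$ be an RGD system \cite[Chapter~8]{AB}. It has a Moufang twin building $(\Delta_+,\Delta_-,\delta_0)$ with a standard twin apartment $\Sigma_\pm=\{w_\pm\mid w\in W\}$. Put
\[
U=\<U_\alpha\mid\alpha>0\>,\qquad U_w=\<U_\alpha\mid\alpha>0,\ w\notin\alpha\>.
\]
For $J=\{s,t\}$, let $w_J$ be the longest element of $W_J$, and put $U_J=U_{w_J}$.

\begin{fact}\label{rgd}
\begin{enumerate}[label=(\roman*)]
\item The group $G$ is transitive on pairs of opposite chambers. Every $w\in W$ is induced on $\Sigma_\pm$ by an element of $G$ that conjugates each $U_\alpha$ to $U_{w\alpha}$.
\item Let $1\neq z\in U_\alpha$. Then $z$ fixes $w_+$ if and only if $w\in\alpha$, and $z$ fixes $w_-$ if and only if $w\notin\alpha$. A panel containing two of these fixed chambers is fixed pointwise. If a panel contains just one of them, then $U_\alpha$ is simply transitive on its other chambers.
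\item Every $U$-orbit on $\Delta_-$ contains exactly one chamber $w_-$, and the stabilizer of $w_-$ in $U$ is $U_w$.
\item The group $U$ is the direct limit of the groups $U_w$ with respect to the inclusions $U_w\leq U_{wi}$, where $i\in S$ and $wi$ is longer than $w$ (see \cite{T86} or \cite[Theorem~8.85]{AB}).
\item The action of $U$ on the $J$-residue of $1_+$ defines a retraction $U\to U_J$ that kills $U_\alpha$ for all positive $\alpha\notin\Phi_J$.
\item If the $J$-residues are isomorphic to one of the polygons \eqref{four}, then $\<U_{\alpha_s},U_{\alpha_t}\>$ is a proper subgroup of the finite $p$-group $U_J$, where $p$ is the characteristic (see \cite{AVM}).
\end{enumerate}
\end{fact}

We do not distinguish between a polygon and its dual.

\begin{defn}[\textbf{Exceptional triangles}]
A set $I=\{r,s,t\}\subseteq S$ is an \emph{exceptional triangle} if the $\{s,t\}$-residues are among the polygons \eqref{four}, and if $m_{rs}$ and $m_{rt}$ are at least $3$ and not both equal to $3$.
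\end{defn}

We work with two families of RGD systems that have an exceptional triangle.

\begin{exm}\label{split}
Let $G$ be a split minimal Kac--Moody group \cite{T87} over $\F_2$ or $\F_3$ with irreducible $2$-spherical Weyl group. Assume that the Coxeter diagram contains a triangle with two labels at least $4$. Over $\F_3$, assume that one of these labels is $6$. The Cartan matrix need not be symmetrizable.

Every $\alpha\in\Phi$ corresponds to a real root $\hat\alpha$ and a coroot $\alpha^\vee$, compatibly with signs and with the action of $W$. We write $\<\alpha,\gamma\>$ for the integer $\hat\alpha(\gamma^\vee)$. A pair $\{\alpha,\gamma\}$ is \emph{prenilpotent} if $\alpha\cap\gamma$ and $(-\alpha)\cap(-\gamma)$ are non-empty. If, in addition, no $i\hat\alpha+j\hat\gamma$ with integers $i,j\geq1$ is a real root, then $U_\alpha$ and $U_\gamma$ commute.
\end{exm}

\begin{exm}\label{twisted}
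Let $|S|=n\geq3$, fix $s\in S$, and put $m_{st}=8$ and $m_{rt}=3$ for all distinct $r,t\in S\setminus\{s\}$. Take two complete simply laced Dynkin diagrams on copies $S'$ and $S''$ of $S$, and join $s'$ to $s''$ by a double bond. The resulting Cartan matrix is symmetrizable, with squared root lengths $1$ and $2$. Let $\tilde G$ be its Kac--Moody group over $\F_2$, with root system $\tilde\Phi\subseteq\tilde V$. We have
\begin{equation}\label{long}
[\tilde U_\eta,\tilde U_\zeta]=1\quad\text{whenever }(\eta,\zeta)\geq1,
\end{equation}
since such a pair is prenilpotent and $i\hat\eta+j\hat\zeta$ has squared length at least $4$. The remaining commutator relations are those of finite root systems of rank two, and over $\F_2$ they do not depend on root lengths. So the involution $\sigma$ interchanging $S'$ and $S''$ acts on $\tilde G$.

Write $\tilde V=V_+\perp V_-$ for the eigenspace decomposition of $\sigma$. We identify $V_+$ with $V$, where $\alpha_i$ is a positive multiple of $\alpha_{i'}+\alpha_{i''}$, and we identify $W$ with the centralizer of $\sigma$ in $\tilde W$. For $\alpha\in\Phi$, let $\tilde\Phi_\alpha$ be the set of roots of $\tilde\Phi$ whose $V_+$-component is a positive multiple of $\alpha$. Every such set is a $W$-translate of the set of positive roots of some $\tilde\Phi_{\{i',i''\}}$. Let $U_\alpha$ be the group of fixed points of $\sigma$ in $\<\tilde U_\eta\mid\eta\in\tilde\Phi_\alpha\>$.

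By H\'ee's extension of the Suzuki--Ree construction \cite{He}, the $U_\alpha$ form an RGD system of type $(W,S)$ in the group $G$ they generate. Its rank two residues are ${}^2F_4(2)$ and the projective plane of order $2$. Every triple containing $s$ is an exceptional triangle.
\end{exm}

\section{Definition of bends}

We first cut automorphisms into pieces.

\begin{lem}\label{cut}
Let $g$ be an automorphism of a building that fixes a chamber, and let $A$ be a union of components of $\supp g$. Then $gA=A$, and the map $g_A$ that equals $g$ on $A$ and the identity elsewhere is an automorphism. It equals $g$ on $E(A)$.
\end{lem}

\begin{proof}
The automorphism $g$ permutes the components of $\supp g$. Each component contains a chamber $x$ adjacent to a fixed chamber. Then $gx$ is adjacent to $x$, so the component is $g$-invariant. Hence $g_A$ is a bijection. It agrees with $g$ on the panels that meet $A$, and with the identity on all other panels. So it maps panels onto panels of the same type.
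\end{proof}

\begin{defn}[\textbf{Bends}]
A \emph{bend} of a twinning $\delta$ is a pair $b=(h_+,h_-)\in\Aut\Delta_+\times\Aut\Delta_-$, with supports $A_+$ and $A_-$, such that
\[
\delta(h_+x,h_-y)=\delta(x,y)\quad\text{for all }(x,y)\in A_+\times A_-.
\]
We call $A_+$ the \emph{positive support} of $b$, and we define
\[
\delta^b(x,y)=\begin{cases}\delta(h_+x,y)&\text{if }(x,y)\in A_+\times A_-,\\ \delta(x,y)&\text{otherwise.}\end{cases}
\]
The bend is \emph{proper} if $\delta^b\neq\delta$ and $A_-\cap E(\Sigma')=\emptyset$ for some apartment $\Sigma'$ of $\Delta_-$.
\end{defn}

\begin{prop}
If $b$ is a bend of $\delta$, then $\delta^b$ is a twinning.
\end{prop}

\begin{proof}
For fixed $y$, the map $\delta^b(\cdot,y)$ is $\delta(h_+\,\cdot,y)$ if $y\in A_-$, and $\delta(\cdot,y)$ otherwise. This gives (Tw$+$). For fixed $x$, the map $\delta^b(x,\cdot)$ is $\delta(x,h_-^{-1}\,\cdot)$ if $x\in A_+$, and $\delta(x,\cdot)$ otherwise. This gives (Tw$-$).
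\end{proof}

The next lemma adapts the proof of Tits's rigidity theorem \cite[Theorem~4.1.1]{T74}.

\begin{lem}\label{propagate}
Let $Y\subseteq\Delta_+$ be a connected set containing an apartment, and let $\delta,\delta'$ be twinnings that agree on $E(Y)\times\Delta_-$. Let $c\in Y$ be opposite $d\in\Delta_-$. Then every isomorphism $\tau\colon\delta\to\delta'$ fixing $E(c)\cup\{d\}$ pointwise fixes $Y\cup\Delta_-$ pointwise. In particular, an automorphism of a twinning that fixes $E(c)$ pointwise and fixes a chamber opposite $c$ is trivial.
\end{lem}

\begin{proof}
Call a chamber $x$ \emph{good} if $\tau$ fixes $E(x)$ pointwise. If $x\in Y$ and $y\in\Delta_-$ are opposite and both fixed, then by Fact~\ref{twin}(i), $x$ is good if and only if $y$ is good.

Suppose that both are good, and let $x'\in Y$ be $i$-adjacent to $x$. By thickness, the $i$-panel of $y$ contains a chamber $y'$ opposite both $x$ and $x'$. Then $y'$ is good, and so is $x'$. Starting from $(c,d)$, we see that all chambers of $Y$ are good.

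By Fact~\ref{twin}(ii), every fixed chamber of $\Delta_-$ is now good. Since $\Delta_-$ is connected, all its chambers are fixed. For the last claim, take $Y=\Delta_+$.
\end{proof}

\begin{prop}\label{unique}
Let $b$ be a proper bend and $b'$ any bend of $\delta$, possibly $(1,1)$. Let $A$ and $A'$ be their positive supports, and suppose that $E(A)\cap A'=\emptyset$. Let $Y\subseteq\Delta_+$ be a connected set containing an apartment, with $E(Y)\cap(A\cup A')=\emptyset$, and let $c\in Y$ be opposite $d$. Then no isomorphism $\delta^b\to\delta^{b'}$ fixes $E(c)\cup\{d\}$ pointwise.
\end{prop}

\begin{proof}
Suppose that $\tau$ is such an isomorphism. Lemma~\ref{propagate} gives $\tau_-=1$, so $\delta^{b'}(\tau x,\cdot)=\delta^b(x,\cdot)$ for all $x$. For $x\notin A\cup A'$, the right-hand side equals $\delta^{b'}(x,\cdot)$, and Fact~\ref{twin}(iii) gives $\tau x=x$. Hence $A\cap\supp\tau_+$ is a union of components of $\supp\tau_+$. By Lemma~\ref{cut}, we have $\tau A=A$, and there is an automorphism $g$ of $\Delta_+$ that equals $\tau$ on $A$ and the identity elsewhere. Since $A\cap A'=\emptyset$, we obtain
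\[
\delta(gx,y)=\delta^b(x,y)\quad\text{for all }x,y.
\]
As $b$ is proper, there is an apartment $\Sigma'$ such that $\delta(gx,y)=\delta(x,y)$ for all $x$ and all $y\in E(\Sigma')$. A chamber $x$ fixed by $g$ is opposite some chamber of $\Sigma'$, so $g$ fixes $E(x)$ pointwise by Fact~\ref{twin}(i). Since $g$ fixes $c$, it is the identity. Thus $\delta^b=\delta$, a contradiction.
\end{proof}

\section{Constructions of commuting root groups}

From now on, $G$ is as in Example~\ref{split} or Example~\ref{twisted}, the set $I=\{r,s,t\}$ is an exceptional triangle, and $J=\{s,t\}$. Put $\beta=s\alpha_t$ and $\beta'=t\alpha_s$, and define
\[
\Psi=\{\alpha\in\Phi\mid\alpha>0\text{ and some }w\in W\text{ lies neither in }\alpha\text{ nor in }\beta\cap\beta'\}.
\]
Our aim is to find a root group that commutes with $U_\alpha$ for all $\alpha\in\Psi$.

\subsection{The hyperbolic plane of the triangle}

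The form on $V_I$ has signature $(2,1)$. Let $\HH$ be the sheet of $\{q\in V_I\mid(q,q)=-1\}$ on which the inequalities $(\alpha_i,q)\geq0$, $i\in I$, define a compact triangle $T$. Its angles are $\pi/m_{ij}$, and its $W_I$-translates, which we call \emph{tiles}, tessellate $\HH$. The vertices of $T$ are positive multiples of the basis dual to $(\alpha_i)_{i\in I}$. Hence all three coefficients of a point of $\HH$ are negative.

For a unit vector $\mu\in V_I$, let $H(\mu)$ be the half-plane $\{q\in\HH\mid(\mu,q)\geq0\}$, and let $\partial\mu$ be the line bounding it. The lines $\partial\alpha$ with $\alpha\in\Phi_I$ are the \emph{walls}. By Fact~\ref{roots}(ii), inclusions between roots of $\Phi_I$ can be read off from their half-planes.

\begin{lem}\label{tile}
Every triangle bounded by three walls is a tile.
\end{lem}

\begin{proof}
Let $m$ be the largest label of $I$. The triangle has area at most $\pi(1-3/m)$. At most one label is $3$, so a tile has area at least $\pi(5/12-1/m)$. Hence the triangle consists of at most two tiles. Two tiles cannot form a triangle, because $T$ has no right angle.
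\end{proof}

\begin{lem}\label{region}
The region $D=H(\alpha_s)\cap H(\alpha_t)\cap H(s\alpha_r)\cap H(t\alpha_r)$ contains a non-empty open arc in its boundary at infinity, and $D\subseteq H(\alpha)$ for all $\alpha\in\Psi\cap\Phi_I$.
\end{lem}

\begin{proof}
We have $c_{st}\geq1/\sqrt2$. Both $c_{rs}$ and $c_{rt}$ are at least $1/2$, and one of them is at least $1/\sqrt2$. So the numbers
\begin{align*}
(s\alpha_r,\alpha_t)&=-c_{rt}-2c_{rs}c_{st},\\
(s\alpha_r,t\alpha_r)&=1-2c_{rs}^2-2c_{rt}^2-4c_{rs}c_{rt}c_{st},\\
(t\alpha_r,\beta)&=-(4c_{st}^2-1)c_{rt}-2c_{rs}c_{st}
\end{align*}
are less than $-1$, and the same holds with $s$ and $t$ interchanged. Put $L_s=\partial(s\alpha_r)$ and $L_t=\partial(t\alpha_r)$, and let $o$ be the vertex of $T$ fixed by $W_J$. It follows that $D$ is bounded by the two sides of $T$ through $o$ and by two rays starting at their other endpoints. These rays lie on the ultraparallel lines $L_s$ and $L_t$. This gives the arc. Note also that $T\subseteq D\subseteq H(\beta)\cap H(\beta')$.

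Let $\alpha\in\Psi\cap\Phi_I$. By symmetry, we may assume that some tile lies in $H(-\alpha)\cap H(-\beta)$. Suppose that $D\not\subseteq H(\alpha)$. Since $T\subseteq H(\alpha)$, the wall $\partial\alpha$ meets the interior of $D$. No wall through $o$ does so, and hence $o$ is an interior point of $H(\alpha)$. As $o\in\partial\beta$, the interior of $H(-\beta)$ has points on both sides of $\partial\alpha$. So it meets $\partial\alpha$.

Follow $\partial\alpha$ from the interior of $D$ to the interior of $H(-\beta)$. We leave $D$ at a vertex $v_1\neq o$ of the tessellation, and so we cross $L_s$ or $L_t$ at $v_1$. It is not $L_t$, because $H(-t\alpha_r)$ and $H(-\beta)$ have no common tile by Fact~\ref{roots}(i). So $v_1$ lies on the ray $L_s\cap H(\alpha_s)$.

The walls $\partial\alpha_s$, $L_s$ and $\partial\beta$ bound the tile $sT$, whose vertex $v_2=L_s\cap\partial\beta$ does not lie on that ray. We therefore cross $\partial\beta$ at a point $v_3$ in the interior of $H(-s\alpha_r)$. By Lemma~\ref{tile}, the triangle $v_1v_2v_3$ is a tile. Its side $v_1v_2$ contains the side of $sT$ on $L_s$, so it is the neighbor of $sT$ across $L_s$. Both tiles have a side on $\partial\beta$. Hence their angles at $v_2$ add up to $\pi$, which contradicts $m_{rt}\geq3$.
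\end{proof}

Fix an interior point $q_0$ of $T$, and put $|\alpha|=(\alpha,q_0)$ for positive roots $\alpha\in\Phi$. We have $|\alpha_i|\geq0$, with equality if and only if $i$ is neither in $I$ nor joined to $I$ in the diagram. By Fact~\ref{roots}(iii), there is an $\varepsilon>0$ such that every positive root $\alpha$ satisfies $|\alpha|\geq\varepsilon$ or $|\alpha|=0$. In the second case, $\alpha$ lies in $\Phi_{S\setminus I}$ and is orthogonal to $V_I$.

\begin{prop}\label{far}
For every $K>0$ there is a negative root $\theta\in\Phi_I$ such that $(\alpha,\theta)\geq K|\alpha|$ for all $\alpha\in\Psi$.
\end{prop}

\begin{proof}
First let $\alpha\in\Psi\setminus\Phi_I$ with $|\alpha|>0$, and let $\bar\alpha\neq0$ be its orthogonal projection to $V_I$. For $w\in W_I$, the root $w^{-1}\alpha$ is positive and not orthogonal to $V_I$, so $(\bar\alpha,wq_0)\geq\varepsilon$. The orbit $W_Iq_0$ meets every half-plane and every horodisc, and hence $(\bar\alpha,\bar\alpha)<0$. Thus $\bar\alpha=-\rho q_\alpha$, with $q_\alpha\in\HH$ and
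\[
\rho\geq\rho_0:=\varepsilon/\cosh(\operatorname{diam}T).
\]
By Fact~\ref{roots}(i), one of $(q_\alpha,\beta)$ and $(q_\alpha,\beta')$ is less than $1/\rho_0$. So all the points $q_\alpha$ lie within a fixed distance of $H(-\beta)\cup H(-\beta')$.

By Lemma~\ref{region}, we can now choose a unit vector $\mu\in V_I$ such that $H(\mu)$ lies in $D$ and contains none of the points $q_\alpha$. Then
\begin{equation}\label{positive}
(\alpha,\mu)\geq0\quad\text{and}\quad(\alpha,q)\geq0\qquad\text{for all }\alpha\in\Psi\text{ and }q\in\partial\mu.
\end{equation}
Indeed, for $\alpha\in\Phi_I$ this follows from $H(\mu)\subseteq H(\alpha)$. For $|\alpha|=0$ it is trivial. In the remaining case it follows from $\bar\alpha=-\rho q_\alpha$ and $q_\alpha\notin H(\mu)$.

The vectors $x\mu+yq$ with $x,y>0$ and $q\in\partial\mu$ form an open cone $\mathcal C$ in $V_I$. It contains the isotropic vector $\xi=\mu+q$, for a fixed $q\in\partial\mu$. Since $W_I$ is cocompact, there are roots $\theta_k\in\Phi_I$ whose half-planes shrink to the point at infinity represented by $\xi$. Then $\theta_k=a_k\xi_k$ with $a_k\to\infty$ and $\xi_k\to\xi$. For large $k$, the root $\theta_k$ is negative and $\theta_k-Kq_0\in\mathcal C$. Now apply \eqref{positive}.
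\end{proof}

\subsection{Quadrangles and hexagons}

In this subsection, $G$ is as in Example~\ref{split}.

\begin{lem}\label{nested}
If $\gamma\subseteq\alpha$ are roots, then $\<\gamma,\alpha\>\geq1$ and $\<\alpha,\gamma\>\geq1$.
\end{lem}

\begin{proof}
We may assume that $\gamma$ is simple, so that $\alpha$ is positive. Since $r_\alpha\notin\alpha$, we have $r_\alpha\notin\gamma$. So $\hat\gamma-\<\gamma,\alpha\>\hat\alpha$ is negative, which gives the first inequality. For the second, use $-\alpha\subseteq-\gamma$.
\end{proof}

The reduction to $\hat\eta=\hat\alpha+\hat\gamma$ in the next proof is known; compare condition (PP) in \cite{CR}.

\begin{prop}\label{commsplit}
There is a negative root $\gamma$ with $[U_\gamma,U_\alpha]=[U_{-\gamma},U_{-\alpha}]=1$ for all $\alpha\in\Psi$.
\end{prop}

\begin{proof}
Take $\theta$ from Proposition~\ref{far} with $K=1/\varepsilon$. Choose roots $\mu,\nu\in\Phi_I$ whose half-planes are disjoint and lie in $H(\theta)$. By Lemma~\ref{nested}, the integers $a=-\<\nu,\mu\>$ and $a'=-\<\mu,\nu\>$ are positive. Interchanging $\mu$ and $\nu$ if necessary, we assume $a\geq a'$. Put $\gamma=r_\mu\nu$. Then
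\[
\gamma\subseteq\mu\subseteq\theta,\qquad\hat\gamma=\hat\nu+a\hat\mu,\qquad\gamma^\vee=\nu^\vee+a'\mu^\vee.
\]
In particular, $\gamma$ is negative and $\<\mu,\gamma\>=a'$.

Let $\alpha\in\Psi$. It suffices to show that $\{\alpha,\gamma\}$ is prenilpotent and that there is no real root $\hat\eta=i\hat\alpha+j\hat\gamma$ with $i,j\geq1$. If $|\alpha|=0$, then the two roots are orthogonal, hence prenilpotent, and $i\hat\alpha+j\hat\gamma$ has coefficients of both signs.

Otherwise $(\alpha,-\theta)\leq-1$, so $\theta\subseteq\alpha$ by Fact~\ref{roots}(i), and the pair is again prenilpotent. Suppose that $\eta$ exists. Then $\gamma\subseteq\eta\subseteq\alpha$. Since $2=i\<\alpha,\eta\>+j\<\gamma,\eta\>$, Lemma~\ref{nested} gives $i=j=\<\gamma,\eta\>=1$. Hence $r_\eta\gamma=-\alpha$, and so
\[
\alpha^\vee+\gamma^\vee=k\eta^\vee
\]
for some integer $k$. Put $l=\<\mu,\alpha\>\geq1$. Evaluating $\hat\gamma$ on this equation gives $k=\<\nu,\alpha\>+al+2$. Evaluating $\hat\mu$ shows that $k$ divides $l+a'$. But $0<l+a'\leq al+1<k$, a contradiction.
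\end{proof}

\subsection{Octagons}

\begin{prop}\label{commtwisted}
Proposition~\ref{commsplit} also holds for the groups of Example~\ref{twisted}.
\end{prop}

\begin{proof}
We show that $\gamma=\theta$ works if $K$ is large. Let $\alpha\in\Psi$, $\eta\in\tilde\Phi_\alpha$ and $\zeta\in\tilde\Phi_\theta$. The $V_+$-components of $\eta$ and $\zeta$ are $a\alpha$ and $a'\theta$, where $a,a'$ belong to a fixed finite set of positive numbers.

The $V_-$-component $\zeta_-$ lies in the span of the vectors $\alpha_{i'}-\alpha_{i''}$ for $i=s,t,r$. Their Gram matrix
\[
\begin{pmatrix}2+\sqrt2&-1&-1\\-1&2&-1\\-1&-1&2\end{pmatrix}
\]
is positive definite, and $(\zeta_-,\zeta_-)=1-a'^2\leq1$. So $\zeta_-$ lies in a bounded set that does not depend on $K$.

The coefficients of $\eta$ at $i'$ and $i''$ are non-negative, and their sum is a bounded multiple of the coefficient of $\alpha$ at $i$. As the diagram is complete, all $|\alpha_i|$ are positive. Hence $|\alpha|\geq\varepsilon$ and $(\eta,\zeta_-)\geq-\kappa|\alpha|$, with a constant $\kappa$ independent of $K$ and $\alpha$. For large $K$ we obtain
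\[
(\eta,\zeta)=aa'(\alpha,\theta)+(\eta,\zeta_-)\geq(aa'K-\kappa)|\alpha|\geq1.
\]
Now apply \eqref{long} to $\eta,\zeta$ and to $-\eta,-\zeta$.
\end{proof}

\section{Construction of a proper bend}\label{construction}

Fix $\gamma$ as in Proposition~\ref{commsplit} or~\ref{commtwisted}, and fix a root elation $1\neq z\in U_\gamma$. We write $z_\pm$ for its action on $\Delta_\pm$. Let $C$ be the centralizer of $z$ in $U$.

By Fact~\ref{rgd}(v) and (vi), there is a nonzero homomorphism $\chi\colon U\to\F_p$ that factors through the retraction onto $U_J$ and vanishes on $U_{\alpha_s}$ and $U_{\alpha_t}$. Put
\[
\Omega=\{w\in W\mid\chi(U_w)\neq0\},\qquad Z=\{uw_-\mid u\in C,\ w\in\Omega\}.
\]
We will show that $z$ fixes $Z$ and that $Z$ separates $\Delta_-$.

\begin{lem}\label{fixed}
If $w\in\Omega$, then $U_w\leq C$ and $w\notin\gamma$. If, moreover, $i\in S$ and $wi$ is shorter than $w$, then $z$ fixes the $i$-panel of $w_-$ pointwise.
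\end{lem}

\begin{proof}
Some non-simple positive root of $\Phi_J$ does not contain $w$. This root is a non-negative combination of $\beta$ and $\beta'$, so $w\notin\beta\cap\beta'$. Hence all positive roots not containing $w$ belong to $\Psi$, and so $U_w\leq C$.

The positive root $-\gamma$ is not in $\Psi$, since $U_\gamma$ and $U_{-\gamma}$ do not commute. So $w\in-\gamma$. If $wi$ is shorter than $w$, then $wi\in-\gamma$ as well, by convexity. Now use Fact~\ref{rgd}(ii).
\end{proof}

In particular, $z$ fixes $Z$ pointwise. The separating function is a variant of a Fox derivative.

\begin{lem}\label{lambda}
There is a map $\lambda\colon\Delta_-\setminus Z\to\F_p$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is constant on every panel that misses $Z$, and on every component of $\supp z_-$.
\item For $u\in U_J$, it takes the value $\chi(u)$ on $u\Sigma_-\setminus Z$.
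\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the permutation module $\F_p[U/C]$, and let $e\in M$ be the basis vector of the trivial coset. For every $w\in W$, the map
\[
U_w\to M\rtimes U,\qquad v\mapsto(\chi(v)e,v)
\]
is a homomorphism, because either $\chi(U_w)=0$ or $U_w$ fixes $e$. By Fact~\ref{rgd}(iv), these maps extend to a homomorphism $u\mapsto(f(u),u)$ on $U$. Thus $f(uv)=f(u)+uf(v)$. Let $f_e(u)$ be the coefficient of $e$ in $f(u)$. For $v\in U_w$ we get
\[
f_e(uv)=\begin{cases}f_e(u)+\chi(v)&\text{if }u\in C,\\ f_e(u)&\text{otherwise.}\end{cases}
\]
So $f_e$ is constant on $uU_w$, unless $u\in C$ and $w\in\Omega$. By Fact~\ref{rgd}(iii), the formula $\lambda(uw_-)=f_e(u)$ defines a map on $\Delta_-\setminus Z$. It satisfies (ii).

Every panel $P$ of $\Delta_-$ is the $i$-panel of a chamber $uw_-$, with $u\in U$ and $wi$ shorter than $w$. Its other chambers are the $uv(wi)_-$ with $v\in U_w$. So $\lambda$ is constant on $P\setminus Z$, unless $u\in C$ and $w\in\Omega$. In that case $P$ meets $Z$, and $z$ fixes $P$ pointwise by Lemma~\ref{fixed}. This proves (i).
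\end{proof}

\begin{prop}\label{bend}
There are components $A_\pm$ of $\supp z_\pm$ with $A_\pm\cap E(\Sigma_\pm)=\emptyset$ such that $b_0=(z_{A_+},z_{A_-})$ is a proper bend of $\delta_0$.
\end{prop}

\begin{proof}
Choose $u\in U_J$ with $\chi(u)=1$. Since $w_J\in\Omega$, we have $u\in C$. Let $P$ be a panel meeting $\Sigma_-$ on the wall of $\gamma$. Then $z$ fixes exactly one chamber of $uP$. Let $A_-$ be the component of $\supp z_-$ containing the other chambers of $uP$. By Lemma~\ref{lambda}, we have $\lambda=1$ on $A_-$, so $A_-$ misses $\Sigma_-$. A panel meeting $\Sigma_-$ is fixed pointwise by $z$ or contains a chamber of $\Sigma_-$ moved by $z$. Hence $A_-$ misses $E(\Sigma_-)$.

Replacing every $U_\alpha$ by $U_{-\alpha}$ interchanges the two halves. So the same conclusions hold in $\Delta_+$ for every nontrivial element of $U_{-\gamma}$. Conjugating with an element that induces $r_\gamma$, we obtain them for $z$. Thus there are a component $A_+$ of $\supp z_+$ missing $E(\Sigma_+)$, and a panel $Q$ with a chamber $x$ fixed by $z$, such that $Q\setminus\{x\}\subseteq A_+$.

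As $z$ preserves $\delta_0$, Lemma~\ref{cut} shows that $b_0$ is a bend. By Fact~\ref{twin}(ii), some $y\in A_-$ is opposite $x$. Let $x'$ be the unique chamber of $Q$ not opposite $y$. Then $x'\in A_+$, and
\[
\delta_0^{b_0}(x',y)=\delta_0(zx',y)=1\neq\delta_0(x',y).
\]
So $b_0$ is proper.
\end{proof}

This already gives explicit examples.

\begin{coro}
If $G$ is as in Example~\ref{split} over $\F_2$, then $(\Delta_+,\Delta_-,\delta_0^{b_0})$ is not Moufang.
\end{coro}

\begin{proof}
Let $g\in G$ induce $r_\gamma$ on $\Sigma_\pm$. Let $P$ be a panel meeting $\Sigma_+$ on the wall of $\gamma$, and let $x_0$ be its chamber fixed by $z$. For $x\in P\setminus\{x_0\}$, the chambers whose projection to $P$ is $x$ form a connected subset of $\supp z_+$. This subset contains $x\notin A_+$, so it misses $E(A_+)$. Hence $E(A_+)$ projects to $x_0$, while $g^{-1}A_+$ projects to $g^{-1}x_0\neq x_0$.

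Suppose that an automorphism $\psi$ of $\delta_0^{b_0}$ maps the opposite pair $(1_+,1_-)$ to the opposite pair $(g1_+,g1_-)$. Each panel of $1_+$ has three chambers, exactly one of which is not opposite $1_-$. So $\psi$ and $g$ agree on $E(1_+)$. Then $g^{-1}\psi$ contradicts Proposition~\ref{unique}, applied with $b=b_0$, $b'=g^{-1}b_0g$ and $Y=\Sigma_+$.
\end{proof}

\section{Twin buildings without automorphisms}

We now bend infinitely often, in smaller and smaller parts of $\Delta_+$.

\subsection{Domains}

Let $X$ be the Davis realization of the locally finite building $\Delta_+$. It is a proper CAT(0) space on which $G$ acts cocompactly. We identify chambers with their centers. A \emph{domain} is an open subset of $\overline X=X\cup\partial X$ that meets $\partial X$.

\begin{fact}\label{cat}
\begin{enumerate}[label=(\roman*)]
\item The space $\partial X$ has no isolated points. For any two domains $O,O'$ there is a $g\in G$ with $g(\overline X\setminus O)\subseteq O'$.
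\item There is an $R$ such that, for all $o,x\in X$, some geodesic ray from $o$ passes within distance $R$ of $x$.
\item Every nontrivial automorphism of $\Delta_+$ has unbounded displacement.
\end{enumerate}
\end{fact}

Part (ii) is the theorem of Geoghegan and Ontaneda \cite{GO}, and (iii) is that of Abramenko and Brown \cite{AB2}. For (i), note that $W$ is irreducible and neither spherical nor affine. So $G$ contains two independent rank one isometries \cite[\S5]{CF}. Its limit set is $\partial X$. Hence $\partial X$ is perfect, and the pairs of fixed points of rank one elements of $G$ are dense in $\partial X\times\partial X$ \cite[Theorem~1.1]{Ha}. These elements act on $\overline X$ with north--south dynamics \cite[Lemma~III.3.3]{Ba}.

\begin{lem}\label{boundary}
Let $\varphi\in\Aut\Delta_+$, and let $O$ be a domain such that $\varphi$ fixes $O\cap\partial X$ pointwise. Then $\varphi$ fixes all chambers of some domain inside $O$. If $O=\overline X$, then $\varphi=1$.
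\end{lem}

\begin{proof}
Fix $o\in X$ and $\xi\in O\cap\partial X$. On a ray from $o$ that ends in $O$, the displacement of $\varphi$ is at most $d(o,\varphi o)$. By Fact~\ref{cat}(ii), it is at most $d(o,\varphi o)+2R$ on a neighborhood of $\xi$. If $O=\overline X$, this bound holds everywhere, and $\varphi=1$ by Fact~\ref{cat}(iii).

In general, suppose that $\varphi$ moves chambers $x_k$ converging to $\xi$. Choose $g_k\in G$ with $g_kx_k=1_+$. The automorphisms $g_k\varphi g_k^{-1}$ move $1_+$ and satisfy the above bound on larger and larger balls around $1_+$. By local finiteness, a subsequence converges to a nontrivial automorphism of bounded displacement. This contradicts Fact~\ref{cat}(iii).
\end{proof}

In particular, a nontrivial automorphism moves a point of $\partial X$, and so its support contains all chambers of some domain.

\begin{lem}\label{small}
Every domain contains $E(g\Sigma_+)$ for some $g\in G$. It also contains $E(A)$, where $A$ is the positive support of some proper bend of $\delta_0$.
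\end{lem}

\begin{proof}
The automorphisms $z_{A_+}$ and $z_{A_+}^{-1}z_+$ are nontrivial. They fix $E(\Sigma_+)$ and $E(A_+)$ pointwise, respectively. So each of these two sets misses a domain. Now apply Fact~\ref{cat}(i), noting that the $G$-conjugates of $b_0$ are proper bends of $\delta_0$.
\end{proof}

\begin{observation}\label{avoid}
Given finitely many points of $\partial X$, there is a connected set $Y\subseteq\Delta_+$, containing $1_+$ and an apartment, such that none of the points lies in the closure of $E(Y)$. Indeed, apply Lemma~\ref{small} to a domain whose closure misses the points, and join the apartment to $1_+$ by a gallery.
\end{observation}

\subsection{The induction}

A \emph{germ} is a map $E(1_+)\cup\{1_-\}\to\Delta_+\cup\Delta_-$. There are countably many germs. We denote the inclusion by $\iota$.

\begin{lem}\label{persist}
Suppose that a germ does not extend to an isomorphism $\delta\to\delta'$. Then there is a finite set $F\subseteq\Delta_+$ such that the same holds for all pairs of twinnings that agree with $\delta$ and $\delta'$, respectively, on $F\times\Delta_-$.
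\end{lem}

\begin{proof}
Otherwise, let $F$ run through an exhausting sequence of finite sets, and choose an extension for each. By local finiteness, a subsequence converges pointwise to an isomorphism $\delta\to\delta'$ extending the germ.
\end{proof}

\begin{defn}
A \emph{stage} is a pair $(\delta,O)$, where $O$ is a domain missing $E(1_+)$, and $\delta$ is a twinning with $\delta(x,\cdot)=\delta_0(x,\cdot)$ for all chambers $x$ in $O\cup E(1_+)$. Let $\cN(\delta,O)$ be the set of twinnings $\delta'$ with $\delta'(x,\cdot)=\delta(x,\cdot)$ for all $x\notin O$. A stage $(\delta',O')$ \emph{refines} $(\delta,O)$ if $O'\subseteq O$ and $\delta'\in\cN(\delta,O)$.
\end{defn}

Let $(\delta,O)$ be a stage and $O_1\subseteq O$ a domain. Then $O_1$ contains two disjoint domains. So Lemma~\ref{small} gives a proper bend $b$ of $\delta_0$, with positive support $A$, and a domain $O'$ such that
\begin{equation}\label{choice}
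E(A)\subseteq O_1,\qquad O'\subseteq O_1\setminus A.
\end{equation}
Since $\delta=\delta_0$ on $A\times\Delta_-$, the pair $b$ is also a proper bend of $\delta$. Both $(\delta,O')$ and $(\delta^b,O')$ refine $(\delta,O)$.

\begin{lem}\label{branch}
Every stage $(\delta,O)$ has two refinements $(\delta_1,O')$ and $(\delta_2,O')$ such that $\iota$ extends to no isomorphism between a member of $\cN(\delta_1,O')$ and a member of $\cN(\delta_2,O')$.
\end{lem}

\begin{proof}
Choose $Y$ as in Observation~\ref{avoid} and a domain $O_1\subseteq O$ missing $E(Y)$. Choose $b$ and $O'$ as in \eqref{choice}. By Proposition~\ref{unique} with $b'=(1,1)$, the germ $\iota$ does not extend to an isomorphism $\delta^b\to\delta$. Remove from $O'$ the finite set given by Lemma~\ref{persist}.
\end{proof}

\begin{lem}\label{kill}
Let $\jmath\neq\iota$ be a germ. Every stage $(\delta,O)$ has a refinement $(\delta',O')$ such that $\jmath$ does not extend to an automorphism of any member of $\cN(\delta',O')$.
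\end{lem}

\begin{proof}
By Lemma~\ref{persist}, it suffices to find a refinement such that $\jmath$ does not extend to an automorphism of $\delta'$ itself. So we may assume that $\jmath$ extends to an automorphism $\varphi\neq1$ of $\delta$.

We claim that $\varphi_+$ moves a point of $O\cap\partial X$. Otherwise, by Lemmas~\ref{boundary} and~\ref{small}, it fixes some set $E(g\Sigma_+)\subseteq O$ pointwise. Put $y=g1_-$. Then $\delta(\cdot,\varphi y)=\delta(\cdot,y)=\delta_0(\cdot,y)$ on $g\Sigma_+$, and this map takes every value in $W$ there. So $\varphi y=y$ by Fact~\ref{twin}(iii). As $y$ is opposite $g1_+$, Lemma~\ref{propagate} gives $\varphi=1$, a contradiction.

Let $\xi\in O\cap\partial X$ be moved by $\varphi_+$. Choose $Y$ as in Observation~\ref{avoid} for the points $\xi$ and $\varphi^{-1}\xi$. There is an open neighborhood $O_1\subseteq O$ of $\xi$ such that $O_1$, $\varphi^{-1}O_1$ and $E(Y)$ are pairwise disjoint. Choose $b$ and $O'$ as in \eqref{choice}. Then $b'=\varphi^{-1}b\varphi$ is a bend of $\delta$ with positive support $\varphi^{-1}A$, and $\varphi^{-1}$ is an isomorphism $\delta^b\to\delta^{b'}$.

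If an automorphism $\psi$ of $\delta^b$ extended $\jmath$, then $\varphi^{-1}\psi\colon\delta^b\to\delta^{b'}$ would extend $\iota$. This contradicts Proposition~\ref{unique}. So we can take $\delta'=\delta^b$.
\end{proof}

\begin{theorem}\label{rigid}
Let $(\Delta_+,\Delta_-,\delta_0)$ be the twin building of a group as in Example~\ref{split} or~\ref{twisted}, and let $F\subseteq\Delta_+$ be finite. Then there are $2^{\aleph_0}$ pairwise non-isomorphic twinnings of $\Delta_+$ and $\Delta_-$ that agree with $\delta_0$ on $F\times\Delta_-$ and have trivial automorphism group. In particular, none of them is Moufang.
\end{theorem}

\begin{proof}
Enumerate the chambers of $\Delta_+$ as $x_1,x_2,\ldots$, and the germs other than $\iota$ as $\jmath_1,\jmath_2,\ldots$. We build a binary tree of stages. Its root is $(\delta_0,O)$, where $O$ misses $F\cup E(1_+)$. To obtain the two successors of a stage on level $k-1$, we remove $x_k$ from its domain, apply Lemma~\ref{kill} to $\jmath_k$, and then apply Lemma~\ref{branch}.

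Along an infinite branch, each map $\delta(x,\cdot)$ is eventually constant. Panels are finite, so the limit is a twinning. It lies in $\cN(\delta,O)$ for every stage $(\delta,O)$ of the branch. Hence each of its automorphisms has germ $\iota$, and is trivial by Lemma~\ref{propagate}.

Suppose that the limits of two branches admit isomorphisms $\psi,\psi'$ onto the same twinning, and that $\psi,\psi'$ have the same germ. Then $\psi^{-1}\psi'$ extends $\iota$, so the branches coincide. Thus only countably many branches lead to a given isomorphism class, and there are $2^{\aleph_0}$ classes.
\end{proof}

\begin{coro}\label{main}
Let $n\geq3$, and let $\Gamma$ be one of $B_2(2)$, $G_2(2)$, $G_2(3)$, ${}^2F_4(2)$. There are $2^{\aleph_0}$ pairwise non-isomorphic thick irreducible $2$-spherical twin buildings of rank $n$ with trivial automorphism group, in which every rank two residue is $\Gamma$ or a projective plane of order $2$ or $3$.
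\end{coro}

\begin{proof}
For the octagon, use Example~\ref{twisted}. In the other cases, take a complete simply laced diagram on $n-1$ nodes and join one more node to all of them by double or triple bonds. Then use Example~\ref{split} over the appropriate field.
\end{proof}

Together with \cite{MR} and \cite[Theorem~8.27]{AB}, this determines which residues force the Moufang property.

\begin{coro}
Let $\mathcal P$ be a class of Moufang polygons containing the projective planes of orders $2$ and $3$, and let $n\geq3$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every thick irreducible $2$-spherical twin building of rank $n$ whose irreducible rank two residues belong to $\mathcal P$ is Moufang.
\item The class $\mathcal P$ contains none of the polygons \eqref{four}.
\end{enumerate}
\end{coro}

\section{Finite presentability}

In this section, $G$ is as in Example~\ref{split}. We need one more known result, namely property (FPRS) of Kac--Moody groups \cite[\S2.1]{CR}. All distances are gallery distances.

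\begin{fact}\label{fprs}
For every $L$ there is an $L'$ such that $U_\gamma$ fixes the ball of radius $L$ around $w_-$ whenever $w$ has distance at least $L'$ from the root $\gamma$.
\end{fact}

Let $\Opp$ be the graph of $\delta_0$-opposite pairs $(x,y)$. Two pairs are joined if they agree in one coordinate and are adjacent in the other. For an apartment $\Sigma'$ of either half, let $\Opp(\Sigma')$ be the subgraph of pairs having a coordinate in $\Sigma'$.

\begin{lem}\label{connected}
The graphs $\Opp(\Sigma')$ and $\Opp$ are connected.
\end{lem}

\begin{proof}
Say $\Sigma'\subseteq\Delta_+$, and fix $x\in\Sigma'$. For $y\in\Delta_-$, let $\pi(y)$ be the chamber of $\Sigma'$ at Weyl distance $\delta_0(x,y)$ from $x$. It is opposite $y$ by Fact~\ref{twin}(iii). If $y,y'$ are $i$-adjacent, then $\pi(y),\pi(y')$ lie in one $i$-panel, and some chamber of the $i$-panel of $y$ is opposite both. So all pairs $(\pi(y),y)$ lie in one component of $\Opp(\Sigma')$. They include all pairs with first coordinate $x$. Adjacent chambers have a common opposite, so this component does not depend on $x$. Finally, any two chambers of $\Delta_+$ lie in an apartment, so $\Opp$ is connected as well.
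\end{proof}

\begin{theorem}\label{fp}
The Kac--Moody groups of Example~\ref{split} are not finitely presented.
\end{theorem}

\begin{proof}
The group $G$ acts vertex-transitively on the connected, locally finite graph $\Opp$. The stabilizers are finite tori, of order prime to $p$. Suppose that $G$ is finitely presented. Then there is an $L$ such that the closed paths of length at most $L$ generate $H_1(\Opp,\F_p)$.

In the proof of Proposition~\ref{commsplit} we have $-\theta\notin\Psi$, and so $\theta$ misses $\Omega$. Choosing $\mu$ and $\nu$ deep inside $\theta$, we can make the distance from $\gamma$ to $\Omega$ as large as we like. By Fact~\ref{fprs}, we may therefore assume that the element $z$ of Section~\ref{construction} fixes every chamber within distance $2L+1$ of $Z$.

Let $\lambda_+\colon\Delta_+\to\F_p$ be the indicator function of $A_+$. Let $\lambda_-$ be the map of Lemma~\ref{lambda}, extended by $0$ on $Z$. Define a $1$-cochain $\omega$ on $\Opp$ by
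\[
\omega\big((x,y),(x,y')\big)=\lambda_+(x)\big(\lambda_-(y')-\lambda_-(y)\big),\qquad\omega\big((x,y),(x',y)\big)=0.
\]
Let $(x,y)$ be an opposite pair. If $\lambda_+$ is not constant on the $L$-ball around $x$, then this ball contains a chamber $x'$ fixed by $z$. If $\lambda_-$ is not constant on the $L$-ball around $y$, then $z$ fixes that ball pointwise. These cannot both happen: the second ball contains a chamber opposite $x'$, and $z$, which has order $p$, fixes no vertex of $\Opp$. So $\omega$ sums to zero along every closed path of length at most $L$. Hence $\omega$ is the coboundary of a function $f$.

For $i\in\{0,1\}$, the set $\lambda_\pm^{-1}(i)\cap\supp z_\pm$ is the support of a nontrivial automorphism, by Lemma~\ref{cut}. By Lemmas~\ref{boundary} and~\ref{small}, which apply to both halves, it contains an apartment $\Sigma_\pm^i$. By Lemma~\ref{connected}, the function $f$ is constant on each of $\Opp(\Sigma_+^0)$, $\Opp(\Sigma_-^0)$ and $\Opp(\Sigma_-^1)$. The first of these graphs meets the other two by Fact~\ref{twin}(ii), so the three constants agree.

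On $\Opp(\Sigma_+^1)$, however, $f(x,y)-\lambda_-(y)$ is constant. This graph also meets both $\Opp(\Sigma_-^0)$ and $\Opp(\Sigma_-^1)$. So the last two constants differ by $1$, a contradiction.
\end{proof}

\end{document}
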